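\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nonumbercorollary}{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\s}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\eps}{\varepsilon}

\title[The diameter sphere theorem \& intermediate Ricci curvature]{The diameter sphere theorem for intermediate Ricci curvature}
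\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The diameter sphere theorem of Grove and Shiohama fails for Ricci curvature, even when the diameter is arbitrarily close to maximal. We prove such a theorem for the second intermediate Ricci curvature: a complete manifold of dimension $n\geq5$ with $\Ric_2\geq2$ and diameter at least $\pi-\frac1{450}$ is homeomorphic to a sphere. No bound on sectional curvature, volume, or injectivity radius is assumed. We show that the classical constant $\frac\pi2$ does not suffice. For $n\geq 2k+2$, we also prove that $\Ric_k\geq k$ and an almost minimal $k$-th eigenvalue force the manifold to be a sphere. The main tool is a deformation lemma that takes the place of Toponogov's theorem.
\end{abstract}

\maketitle

This article is about recognizing spheres from a lower bound on intermediate Ricci curvature. We begin with the condition $\Ric_2\geq2$, which is the first relaxation of $\sec\geq1$ in this family of conditions. By Myers' theorem it implies that the diameter is at most $\pi$.

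\begin{main}\label{thm:sphere}
Let $M$ be a complete Riemannian manifold of dimension $n\geq5$ with $\Ric_2\geq2$. If $\diam M\geq\pi-\frac1{450}$, then $M$ is homeomorphic to $\s^n$.
\end{main}

For $\sec\geq1$, Grove and Shiohama \cite{GS77} reach this conclusion as soon as $\diam M>\frac\pi2$. For $\Ric\geq n-1$, diameter equal to $\pi$ characterizes the unit sphere \cite{Cheng75}, but no smaller value is enough:
\begin{itemize}
\item Anderson \cite{Anderson90} constructed metrics on $\CP^2$ with $\Ric\geq3$ and diameter tending to $\pi$.
\item Otsu \cite{Otsu91} constructed metrics with $\Ric\geq n-1$ and diameter tending to $\pi$ on products of spheres in each dimension $n\geq5$.
\end{itemize}
The known diameter sphere theorems for Ricci curvature therefore carry extra hypotheses. Grove and Petersen \cite{GP90} assume lower bounds on sectional curvature and volume, and Perelman \cite{Perelman95} assumes a lower bound on sectional curvature. The required pinching of the diameter depends on these bounds and on $n$. The condition $\Ric_2\geq2$ provides neither bound (see Remark \ref{rem:negative}), and the constant in Theorem \ref{thm:sphere} is the same in all dimensions.

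We do not expect this constant to be close to optimal. It cannot, however, be replaced by the classical one.

\begin{main}\label{thm:RP}
For every $n\geq3$, there is a metric on $\RP^n$ with $\Ric_2\geq2$ and diameter greater than $\frac\pi2$.
\end{main}

In general, for $1\leq k\leq n-1$, we write $\Ric_k\geq k$ if
\[
\sec(x,y_1)+\dots+\sec(x,y_k)\geq k
\]
whenever $x,y_1,\dots,y_k$ are orthonormal. The extreme cases are $\sec\geq1$ and $\Ric\geq n-1$, and by averaging the condition weakens as $k$ grows.

Much of the theory of positive sectional curvature has been carried over to this setting. There are versions of Synge's theorem \cite{Wilhelm97}, of the Gromoll--Meyer theorem \cite{Wu87,Shen93}, and of Wilking's Connectedness Lemma \cite{GW22}. Kennard, Mouill\'e, and Nienhaus \cite{KMN}, who also survey this work, use the last of these to study Hopf's conjecture for $\Ric_2>0$ under torus symmetry. Reiser and Zarei \cite{RZ} recently obtained local topological restrictions in degrees at least $k+1$. The existing sphere theorems for $\Ric_k$ \cite{Xia97,GW22} are modeled on quarter-pinching and require control of sectional curvature from above or of the conjugate radius. All of these results avoid Toponogov's theorem, which is not available for $k\geq2$ and on which the proof in \cite{GS77} rests.

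Theorem \ref{thm:sphere} is a consequence of the following result for arbitrary $k$.

\begin{main}\label{thm:gap}
Let $M^n$ be a complete Riemannian manifold with $\Ric_k\geq k$ and
\[
\diam M\geq\pi-\frac1{50(k+1)^2}.
\]
Every map from a finite complex of dimension at most $n-k-1$ into $M$ factors, up to homotopy, through a complex of dimension at most $k-1$. In particular, if $2k<n$, then $H_i(M;\Z)=0$ for $k\leq i\leq n-k$.
\end{main}

For $k\geq3$, this leaves room for topology in low degrees. We can exclude it when there are $k$ almost antipodal pairs of points in orthogonal position.

\begin{main}\label{thm:pairs}
For $n\geq2k+2$, there exists $\delta=\delta(n)>0$ with the following property. Let $M^n$ be complete with $\Ric_k\geq k$, and suppose there is a not necessarily continuous map $s\mapsto p_s$ from the unit sphere $\s^{k-1}$ to $M$ such that $d(p_s,p_t)\geq d(s,t)-\delta$ for all $s$ and $t$. Then $M$ is homeomorphic to $\s^n$.
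\end{main}

Let $\lambda_1\leq\lambda_2\leq\dots$ be the positive eigenvalues of the Laplacian. Under $\Ric\geq n-1$, Croke \cite{Croke82} proved that the diameter is close to $\pi$ if $\lambda_1$ is close to $n$. Bertrand \cite{Bertrand07} proved that $M$ contains a subset Gromov--Hausdorff close to $\s^{k-1}$ if $\lambda_k$ is close to $n$. Theorems \ref{thm:sphere} and \ref{thm:pairs} thus have a spectral form.

\begin{nonumbercorollary}
For each $n$ there exists $\eps>0$ such that a complete manifold $M^n$ is homeomorphic to $\s^n$ in each of the following cases:
\begin{enumerate}
\item $\Ric_2\geq2$, $n\geq5$, and $\lambda_1\leq n+\eps$.
\item $\Ric_k\geq k$, $n\geq2k+2$, and $\lambda_k\leq n+\eps$.
\end{enumerate}
\end{nonumbercorollary}

For comparison, the eigenvalue sphere theorems for Ricci curvature pinch $\lambda_{n+1}$ \cite{Petersen99} or $\lambda_n$ \cite{Aubry05}. These hypotheses force $M$ to be Gromov--Hausdorff close to the unit sphere, while ours allow collapse.

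Several questions remain open. Our method does not prove Theorem \ref{thm:sphere} in dimensions three and four, and it does not find the optimal constant. We also do not know whether the diameter alone recognizes spheres when $3\leq k<\frac n2$.

We now describe the main idea. Let $p$ and $q$ be almost antipodal, with distance functions $d_p$ and $d_q$. We make no attempt to exclude critical points of $d_p$. Instead we set
\[
g=-\cos d_p-\Lambda(\cos d_p+\cos d_q),\qquad f(x)=\min_{w\in M}\big[g(w)+\psi(d(w,x))\big],
\]
where $\Lambda$ is large and $\psi$ is \emph{strongly concave}, with $\psi(0)=0$ and $\psi'(0)>0$. If the minimum is attained at $w=x$, then $g$ has bounded slope at $x$. This forces the geodesics from $p$ and $q$ to arrive from nearly opposite directions, which is the information Toponogov's theorem usually provides. If the minimum is attained elsewhere, then the second variation formula turns the concavity of $\psi$ into strict concavity of $f$ on $(k+1)$-planes. Together the two alternatives show that a smoothing of $f$ has only critical points of index at least $n-k$ in the relevant region.

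Three ingredients come from earlier work. Morse theory for partially concave functions is due to Sha \cite{Sha86} and Wu \cite{Wu87}, and our smoothing follows Richberg \cite{Richberg68} and Greene and Wu \cite{GreeneWu79}. Comparing an excess function with a radial barrier is an idea of Abresch and Gromoll \cite{AG90}.

{\bf Organization}.
Sections \ref{sec:Morse} and \ref{sec:support} prepare for the Deformation Lemma, which is proved in Section \ref{sec:deformation}. Theorems \ref{thm:sphere} and \ref{thm:gap} are proved in Section \ref{sec:AC}, Theorem \ref{thm:pairs} in Section \ref{sec:D}, and Theorem \ref{thm:RP} in Section \ref{sec:B}. All Riemannian manifolds are connected, and geodesics have unit speed.

\section{Morse theory with a drift term}\label{sec:Morse}

In this section, $M^n$ is any closed Riemannian manifold and $1\leq\ell\leq n$. For a symmetric bilinear form $B$ on a Euclidean space, let $\sigma_\ell(B)$ be the sum of its $\ell$ largest eigenvalues. This is the maximum of the traces $\tr_PB$ over all $\ell$-planes $P$, so $\sigma_\ell$ is monotone, subadditive, and convex. A \emph{support function} for $f$ at $x$ is a smooth function $\varphi$ near $x$ with $\varphi\geq f$ and $\varphi(x)=f(x)$. Its derivatives are always evaluated at $x$.

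\begin{definition}\label{def:tame}
A continuous function $f$ is \emph{$\ell$-tame} on an open set $U$ if every point of $U$ has a neighborhood $V$, a continuous vector field $X$ on $V$, and constants $c,C>0$, such that at each point of $V$ there is a support function $\varphi$ for $f$ with
\[
\Hess\varphi\leq C\qquad\text{and}\qquad\sigma_\ell(\Hess\varphi)\leq\langle\nabla\varphi,X\rangle-c.
\]
\end{definition}

The drift $X$ has no effect at a critical point of a smooth function. It allows one convex condition to cover both the points where $f$ is partially concave and those where $f$ increases in a definite direction.

\begin{lemma}[Smoothing]\label{lem:smoothing}
Let $f$ be $\ell$-tame on $U$, let $A\subseteq U$ be compact, and let $\eta>0$. On a neighborhood of $A$ there is a Morse function $F$ with $|F-f|<\eta$, all of whose critical points have index at least $n-\ell+1$.
\end{lemma}

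\begin{proof}
The bound $\Hess\varphi\leq C$ makes $f$ semiconcave along geodesics. Hence $f$ is locally Lipschitz, and in coordinates it is locally the sum of a concave function and a smooth one. By Alexandrov's theorem, $f$ is twice differentiable almost everywhere. At such a point, every support function has $\nabla\varphi=\nabla f$ and $\Hess\varphi\geq\Hess f$. Combining the local vector fields by a partition of unity, we find one continuous vector field $X$ near $A$ and one $c>0$ such that
\begin{equation}\label{eq:ae}
\sigma_\ell(\Hess f)\leq\langle\nabla f,X\rangle-c
\end{equation}
almost everywhere.

First we approximate locally. Take normal coordinates at $z\in A$ and a constant $C$ with $|Df|\leq C$ and $D^2f\leq C$ near $z$. For any function with these two bounds, and on a sufficiently small ball about $z$, inequality \eqref{eq:ae} implies the Euclidean inequality
\begin{equation}\label{eq:euclid}
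\sigma_\ell(D^2f)\leq Df\cdot X(z)-\tfrac34c,
\end{equation}
and \eqref{eq:euclid} implies \eqref{eq:ae} with $\frac c2$ in place of $c$. Indeed, the Christoffel symbols and $X-X(z)$ are small and the right-hand sides are bounded. Moreover, for $B\leq C'$, the number $\ell C'-\sigma_\ell(B)$ is the sum of the $\ell$ smallest eigenvalues of the non-negative form $C'-B$. Such a sum changes by a factor close to one under a small change of inner product.

Mollification preserves the two bounds. It also preserves \eqref{eq:euclid}, because $\sigma_\ell$ is convex and monotone and the singular part of $D^2f$ is non-positive. So $A$ is covered by finitely many balls $V_i'\Subset V_i$ such that, on $V_i$, the function $f$ is uniformly approximated by smooth functions $f_i$ satisfying \eqref{eq:ae} with $\frac c2$.

Next we patch. Choose cutoff functions $\chi_i:V_i\to[0,1]$ with compact support and equal to one on $V_i'$. Fix $t\in(0,\frac\eta2)$ so small that subtracting $t\chi_i$ costs at most $\frac c4$ in the inequality, and then choose $|f_i-f|<\frac t4$. On $\bigcup V_i'$ and near $\partial V_i$, the function $f_i-t\chi_i$ exceeds $\min_j(f_j-t\chi_j)$ by at least $\frac t2$. If we replace $\min$ by its convolution with a bump function of sufficiently small support, we therefore obtain a smooth function $F$ on $\bigcup V_i'$ with $|F-f|<\eta$.

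The regularized minimum is concave and non-decreasing, and it commutes with adding constants. So $\nabla F$ is a convex combination of the gradients of the $f_i-t\chi_i$, and $\Hess F$ is bounded above by the same combination of their Hessians. Hence $\sigma_\ell(\Hess F)<\langle\nabla F,X\rangle$. This persists near $A$ after a $C^2$-small perturbation making $F$ a Morse function. At a critical point we have $\sigma_\ell(\Hess F)<0$, so at least $n-\ell+1$ eigenvalues are negative.
\end{proof}

\begin{lemma}\label{lem:Morse}
Let $f:M\to\R$ be continuous, and $\ell$-tame on $\{a<f<b\}$, where $b\leq\infty$.
\begin{enumerate}
\item Let $a<a'<b'<b$, and let $(K,L)$ be a finite CW pair with $\dim K\leq n-\ell$. Every map $(K,L)\to(\{f\leq b'\},\{f\leq a\})$ is homotopic in $M$, relative to $L$, to a map into $\{f<a'\}$.
\item If $b=\infty$, then every compact subset of $\{f>a\}$ lies in a subset of $\{f>a\}$ with the homotopy type of a finite complex of dimension at most $\ell-1$.
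\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $\eta>0$ with $a+4\eta<a'$ and $b'+4\eta<b$, and apply Lemma \ref{lem:smoothing} to $A=\{a+\eta\leq f\leq b'+4\eta\}$. Choose regular values $s\in(a+2\eta,a+3\eta)$ and $t\in(b'+\eta,b'+2\eta)$ of $F$, and put
\[
M_r=\{f\leq a+\eta\}\cup\{x\in A:F(x)\leq r\}.
\]
The set $A\cap F^{-1}[s,t]$ is compact and lies in the interior of $A$. Hence $M_t$ is obtained from $M_s$, up to homotopy, by attaching cells of dimension at least $n-\ell+1$. Since $\{f\leq a\}\subseteq M_s\subseteq\{f<a'\}$ and $\{f\leq b'\}\subseteq M_t$, the claim follows by cellular approximation.

For (2), take $A=\{f\geq a+\eta\}$ and $s$ as before. If $\eta$ is small, the compact manifold with boundary $A\cap\{F\geq s\}$ contains the given set. On it, $-F$ is a Morse function that is maximal along the boundary and has indices at most $\ell-1$.
\end{proof}

\section{Support functions}\label{sec:support}

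In this section and the next, $M^n$ is closed with $\Ric_k\geq k$ and $\diam M<\pi$. We write $C_M$ for constants that depend on $M$. They serve only to verify the first inequality in Definition \ref{def:tame} and its analogues, and they do not affect the constants in our theorems.

Given a geodesic $\gamma:[0,d]\to M$ ending at $x$, we split $Y\in T_xM$ as $Y^\perp+y\gamma'(d)$. We write $Y^\perp(t)$ for the parallel field along $\gamma$ determined by $Y^\perp$, and $R_t(Y^\perp)=\langle R(Y^\perp(t),\gamma')\gamma',Y^\perp(t)\rangle$. For a smooth function $j$ with $j(d)=1$, let $L_j(Y)$ be the length of the curve
\[
t\mapsto\exp_{\gamma(t)}\big(j(t)Y^\perp(t)+\tfrac td\,y\,\gamma'(t)\big),
\]
which ends at $\exp_xY$. The function $L_j$ is smooth near zero, and the variation formulas give
\begin{equation}\label{eq:variation}
L_j(Y)=d+y+\frac12\int_0^d\big(j'^2|Y^\perp|^2-j^2R_t(Y^\perp)\big)\,dt+O(|Y|^3).
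\end{equation}

\begin{lemma}\label{lem:distance}
Let $\gamma:[0,d]\to M$ be a minimal geodesic from $p$ to $x\neq p$.
\begin{enumerate}
\item There is a support function $\rho$ for $d_p$ at $x$ with $\nabla\rho=\gamma'(d)$, $\Hess\rho(\gamma'(d),\cdot)=0$, and $\Hess\rho\leq\cot d+C_M$. Moreover, $\tr_P\Hess\rho\leq(\dim P)\cot d$ for all $P\perp\gamma'(d)$ with $\dim P\geq k$.
\item The function $u=-\cos d_p$ has a support function $\varphi$ at $x$ with
\[
\nabla\varphi=(\sin d)\gamma'(d),\qquad\Hess\varphi\leq C_M,\qquad\sigma_{k+1}(\Hess\varphi)\leq-(k+1)u(x).
\]
At $p$, the function $u$ is smooth, has zero gradient, and satisfies the same bounds.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho(\exp_xY)=L_j(Y)$ with $j(t)=\sin t/\sin d$. Then (1) follows from \eqref{eq:variation}. For (2), take $\varphi=-\cos\rho$. Its Hessian has eigenvalue $\cos d$ in the direction $\gamma'(d)$ and equals $(\sin d)\Hess\rho$ on the orthogonal complement. Among any $k+1$ eigenvalues, at least $k$ belong to this complement, so their sum is at most $(k+1)\cos d$.
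\end{proof}

The next lemma is essentially contained in \cite{Wu87}.

\begin{lemma}\label{lem:hemisphere}
For any $q\in M$, each compact subset of $\{d_q>\frac\pi2\}$ lies in a subset of $M$ with the homotopy type of a finite complex of dimension at most $k-1$.
\end{lemma}

\begin{proof}
On $\{d_q>\frac\pi2\}$, the function $-e^{-Nd_q}$ has the support functions $-e^{-N\rho}$, with Hessian $Ne^{-Nd}(\Hess\rho-N\,d\rho^2)$. By Lemma \ref{lem:distance},
\[
\sigma_k(\Hess\rho-N\,d\rho^2)\leq\max\{k\cot d,\ (k-1)C_M-N\}.
\]
This is negative for large $N$. Hence $-e^{-Nd_q}$ is $k$-tame on this set, with $X=0$, and Lemma \ref{lem:Morse}(2) applies.
\end{proof}

We now come to the source of the extra concavity. In the proof, minimality supplies a lower bound on the Hessian in one direction, and we subtract this from an upper bound on its trace over a $(k+1)$-plane.

\begin{lemma}[Concavity of the infimal convolution]\label{lem:inf}
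Let $g:M\to\R$ be continuous, let $\psi:[0,\infty)\to\R$ be continuous and non-decreasing, and set $f(x)=\min_w[g(w)+\psi(d(w,x))]$. Suppose that the minimum for $x$ is attained at a point $w$ with $d=d(w,x)>0$, and that $\psi$ is smooth near $d$ with $\psi''(d)\leq0$. Suppose that $g$ has a support function $G$ at $w$ with $\Hess G\leq C_M$ and
\[
\sigma_{k+1}(\Hess G)+\psi''(d)\leq-\kappa<0.
\]
Then $f$ has a support function $\varphi$ at $x$ with
\[
|\nabla\varphi|=\psi'(d),\qquad\Hess\varphi\leq C_M(1+\psi'(d)),\qquad\sigma_{k+1}(\Hess\varphi)\leq-\kappa.
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimal geodesic from $w$ to $x$. The function $G+\psi(d(\cdot,x))$ has a local minimum at $w$, so $\nabla G=\psi'(d)\gamma'(0)$ by the first variation formula. Since $d(\gamma(t),x)\leq d-t$ for small $t$ of either sign, $G(\gamma(t))+\psi(d-t)$ also has a local minimum at $t=0$. Therefore
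\begin{equation}\label{eq:radial}
\Hess G(\gamma'(0),\gamma'(0))\geq-\psi''(d).
\end{equation}
Using \eqref{eq:variation} with $j=1$, define
\[
\varphi(\exp_xY)=G\big(\exp_wY^\perp(0)\big)+\psi(L_1(Y)).
\]
This is a support function for $f$ at $x$. Its gradient is $\psi'(d)\gamma'(d)$, and
\[
\Hess\varphi(Y,Y)=\Hess G\big(Y^\perp(0),Y^\perp(0)\big)-\psi'(d)\int_0^dR_t(Y^\perp)\,dt+\psi''(d)y^2.
\]
This gives the upper bound on the Hessian and shows that $\gamma'(d)$ is an eigenvector with non-positive eigenvalue.

Let $P\perp\gamma'(d)$ be a $k$-plane, with parallel translate $P_0$ at $w$. The curvature term has non-positive trace on $P$. Applying the definition of $\sigma_{k+1}$ to $P_0\oplus\R\gamma'(0)$ and using \eqref{eq:radial}, we get
\[
\tr_P\Hess\varphi\leq\tr_{P_0}\Hess G\leq\sigma_{k+1}(\Hess G)+\psi''(d)\leq-\kappa.
\]
So the $k$ largest eigenvalues on $\gamma'(d)^\perp$ have sum at most $-\kappa$, and the remaining ones are negative. It follows that $\sigma_{k+1}(\Hess\varphi)\leq-\kappa$.
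\end{proof}

\section{Deformation Lemma}\label{sec:deformation}

Throughout this section, $\ell=k+1$. Given $\theta\in(0,1)$, we choose constants $\lambda$, $S>0$, and $\Lambda$ with
\begin{equation}\label{eq:constants}
\lambda=\frac{2\ell\theta}{1-\theta},\qquad S^2>2(1+2\theta)\big(\ell(1+2\theta)+\lambda S\big),\qquad\Lambda=\frac{3S^2}{2(1-\theta)}.
\end{equation}
The middle inequality holds for all large $S$, and it implies $S>2$. These constants depend only on $k$ and $\theta$.

\begin{lemma}[Deformation Lemma]\label{lem:deformation}
Let $p,q\in M$ satisfy $d(p,q)\geq\pi-\eps$, where $\eps>0$ and $(\Lambda+1)\eps<\delta\leq\theta$. Put
\[
g=-(\Lambda+1)\cos d_p-\Lambda\cos d_q.
\]
If $(K,L)$ is a finite CW pair with $\dim K\leq n-k-1$, then every map $(K,L)\to(M,\{g\leq-\theta\})$ is homotopic, relative to $L$, to a map into
\[
\{\cos d_p>\theta-\delta\}\cap\{\cos d_q<\delta-\theta\}.
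\]
\end{lemma}

\begin{proof}
Set $\delta_0=(\Lambda+1)\eps$ and $m=\max\{-\cos d_p,\cos d_q\}$. The function $m$ is $1$-Lipschitz, and the goal is to reach $\{m<\delta-\theta\}$. The triangle inequality $d_p+d_q\geq\pi-\eps$ implies $\cos d_p+\cos d_q\leq\eps$, and hence
\begin{equation}\label{eq:lower}
g\geq m-\delta_0>-1-\theta.
\end{equation}
By Lemma \ref{lem:distance}, any choice of minimal geodesics from $p$ and $q$ to a point $x$ yields a support function $G$ for $g$ at $x$ with
\begin{equation}\label{eq:G}
\Hess G\leq C_M,\qquad\sigma_\ell(\Hess G)\leq-\ell g(x),\qquad\nabla G=A\xi+B\zeta.
\end{equation}
Here $A=(\Lambda+1)\sin d_p(x)$ and $B=\Lambda\sin d_q(x)$, and $\xi$ and $\zeta$ are the terminal velocities of the two geodesics.

In particular, $g$ is $\ell$-tame on $\{g>0\}$, with $X=0$. By Lemma \ref{lem:Morse}(1), we may assume that $K$ is mapped into $\{g<\frac\theta2\}$.

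Let $C=\ell(1+2\theta)+\lambda S$ and $\tau=S/C$. Define $\psi(t)=St-\frac C2t^2$ on $[0,\tau]$, and extend $\psi$ by a constant to $[0,\infty)$. By \eqref{eq:constants}, $\psi(\tau)=S^2/(2C)>1+2\theta$. Now set
\[
f(x)=\min_{w\in M}\big[g(w)+\psi(d(w,x))\big].
\]
The function $f$ is Lipschitz and $f\leq g$. If $f(x)<\theta$, then \eqref{eq:lower} shows that every minimizer $w$ has $\psi(d(w,x))<1+2\theta$, so $d(w,x)<\tau$. Since $\psi(t)\geq\frac S2t\geq t$ on $[0,\tau]$, it also follows that
\begin{equation}\label{eq:flower}
f\geq m-\delta_0\qquad\text{on }\{f<\theta\}.
\end{equation}

We claim that $f$ is $\ell$-tame on $U=\{-\theta<f<\theta\}$. Fix $x\in U$.

{\bf Case 1}: $f(x)<g(x)$.

A minimizer $w$ is different from $x$. By \eqref{eq:lower} and \eqref{eq:G}, a support function $G$ at $w$ satisfies
\[
\sigma_\ell(\Hess G)+\psi''\leq\ell(1+\theta)-C=-\ell\theta-\lambda S.
\]
Lemma \ref{lem:inf} gives a support function $\varphi$ for $f$ at $x$ with uniformly bounded Hessian from above, with $|\nabla\varphi|\leq S$, and with $\sigma_\ell(\Hess\varphi)\leq-\ell\theta-\lambda S$. Thus
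\begin{equation}\label{eq:case1}
\sigma_\ell(\Hess\varphi)\leq\langle\nabla\varphi,X\rangle-\ell\theta\qquad\text{for every vector $X$ with }|X|\leq\lambda.
\end{equation}
Case 1 is an open condition, so we may take $X=0$ near $x$.

{\bf Case 2}: $f(x)=g(x)$.

Every $G$ as in \eqref{eq:G} is now a support function for $f$ at $x$, and $\sigma_\ell(\Hess G)<\ell\theta$. Moreover, $G(w)\geq g(w)\geq g(x)-S\,d(w,x)$ for $w$ near $x$. Hence
\begin{equation}\label{eq:slope}
|A\xi+B\zeta|\leq S\qquad\text{for all choices of $\xi$ and $\zeta$.}
\end{equation}
Substituting $\Lambda\cos d_q=-g-(\Lambda+1)\cos d_p$, we compute at $x$ that
\begin{align*}
A^2-B^2&=2\Lambda+1+g^2+2(\Lambda+1)g\cos d_p\\
&\geq2\Lambda(1-|g|)+(1-|g|)^2\geq2\Lambda(1-\theta)=3S^2.
\end{align*}
So $A>S$, and then $B>0$ by \eqref{eq:slope}. In particular, $x$ is neither $p$ nor $q$.

Fix one choice $\zeta_0$ of $\zeta$. Squaring \eqref{eq:slope} gives $-2AB\langle\xi,\zeta_0\rangle\geq A^2+B^2-S^2$ for every $\xi$. Since $B\leq\Lambda$, we obtain for all $\xi$ and $\zeta$ that
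\[
\langle A\xi+B\zeta,-\zeta_0\rangle\geq\frac{A^2+B^2-S^2}{2B}-B=\frac{A^2-B^2-S^2}{2B}\geq\frac{S^2}{\Lambda}=\frac23(1-\theta).
\]
Extend $-\lambda\zeta_0$ to a continuous vector field $X$ near $x$ with $|X|\leq\lambda$. Then $\langle\nabla G,X\rangle\geq\frac43\ell\theta$ for all the functions $G$ at $x$. Limits of minimal geodesics are minimal, so $\langle\nabla G,X\rangle\geq\frac76\ell\theta$ for all the functions $G$ at all points of some neighborhood $V\subseteq U$ of $x$. At points of $V$ that fall under Case 2, we conclude that
\[
\sigma_\ell(\Hess G)\leq\langle\nabla G,X\rangle-\tfrac16\ell\theta.
\]
At the other points of $V$, we use \eqref{eq:case1} with the same $X$. This proves the claim.

To finish, note that $K$ is mapped into $\{f\leq\frac\theta2\}$ and $L$ into $\{f\leq-\theta\}$. Lemma \ref{lem:Morse}(1), applied with $a=-\theta$, $a'=\delta-\delta_0-\theta$, $b'=\frac\theta2$, and $b=\theta$, deforms the map into $\{f<a'\}$. By \eqref{eq:flower}, this set lies in $\{m<\delta-\theta\}$.
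\end{proof}

We use the lemma once with $\theta$ small and once with $\theta$ close to one.

\begin{corollary}\label{cor:deformation}
Let $p,q\in M$, and let $(K,L)$ be a finite CW pair with $\dim K\leq n-k-1$.
\begin{enumerate}
\item If $d(p,q)\geq\pi-\frac1{50(k+1)^2}$, then every map $K\to M$ is homotopic to a map into $\{d_q>\frac\pi2\}$.
\item For each $r\in(0,1]$ there exist $r'\in(0,r)$ and $\eps>0$, depending only on $k$ and $r$, with the following property. If $d(p,q)\geq\pi-\eps$, then every map $(K,L)\to(M,B(p,r'))$ is homotopic, relative to $L$, to a map into $B(p,r)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $\delta=\theta=\frac1{4\ell}$ and $S=\frac52\sqrt\ell$, and ignore $L$. Since $\ell\geq2$, we have $\theta\leq\frac18$ and $\lambda\leq\frac47$. The right-hand side of the inequality in \eqref{eq:constants} is at most $\frac{25}8\ell+\frac{25}7\sqrt\ell$, which is less than $S^2=\frac{25}4\ell$. Moreover $\Lambda\leq\frac{75}7\ell$, so $\Lambda+1<12\ell$. For $\eps=\frac1{50\ell^2}$ we get $(\Lambda+1)\eps<\frac1{4\ell}$, and the Deformation Lemma applies.

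For (2), choose $\theta\in(\frac12,1)$ with $2\theta-1>\cos r$. Put $\delta=1-\theta$, and choose $\eps<\delta/(\Lambda+1)$. Then $\{\cos d_p>\theta-\delta\}\subseteq B(p,r)$. Since $g\leq-1+(\Lambda+1)(1-\cos d_p)$, the set $\{g\leq-\theta\}$ contains a ball $B(p,r')$ whose radius depends only on $\theta$ and $\Lambda$.
\end{proof}

\section{Proofs of Theorems \ref{thm:sphere} and \ref{thm:gap}}\label{sec:AC}

A complete manifold with $\Ric_k\geq k$ has $\Ric\geq n-1$. It is therefore closed, with finite fundamental group and diameter at most $\pi$. If the diameter equals $\pi$, it is the unit sphere \cite{Cheng75} and there is nothing to prove. So here and in Section \ref{sec:D} we assume $\diam M<\pi$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $p$ and $q$ realize the diameter. By Corollary \ref{cor:deformation}(1), a map from a finite complex of dimension at most $n-k-1$ can be deformed into $\{d_q>\frac\pi2\}$. Its image is compact, so the first claim follows from Lemma \ref{lem:hemisphere}.

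Apply this to the inclusion of the $(n-k-1)$-skeleton of a triangulation of $M$. In degrees $i\leq n-k-1$, the inclusion is surjective on homology and injective on cohomology. In degrees $i\geq k$, it induces zero. Hence homology and cohomology, with any local coefficients, vanish for $k\leq i\leq n-k-1$. If $2k<n$, this range includes $i=k$. Poincar\'e duality with coefficients in the orientation system then gives $H_{n-k}(M;\Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
We apply Theorem \ref{thm:gap} with $k=2$. Since $n\geq5$, the inclusion of the $2$-skeleton of $M$ factors through a graph, up to homotopy. This inclusion is an isomorphism on fundamental groups, so $\pi_1(M)$ embeds in a free group. Being finite, it is trivial. Theorem \ref{thm:gap} also gives $H_i(M;\Z)=0$ for $2\leq i\leq n-2$, and $H_{n-1}(M;\Z)=0$ by duality. So $M$ is a homotopy sphere, and it is homeomorphic to $\s^n$ by Smale's theorem \cite{Smale61}.
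\end{proof}

\section{Proof of Theorem \ref{thm:pairs}}\label{sec:D}

The plan is to move a low-dimensional cycle close to $p_s$, continuously in $s$. This sweeps out a cycle of dimension $k+1$ near the points $p_s$, where partial concavity leaves no room for it. We need the following well-known excess estimate.

\begin{lemma}\label{lem:excess}
For every $n$ and $\eta>0$ there exists $\delta>0$ such that, if $M^n$ is closed with $\Ric\geq n-1$ and $d(p,q)\geq\pi-\delta$, then $d_p+d_q\leq\pi+\eta$ on $M$.
\end{lemma}

\begin{proof}
Let $v(t)$ be the fraction of the volume of $\s^n$ contained in a ball of radius $t$, and let $D=d(p,q)$. Suppose $d_p(x)+d_q(x)=D+2t$ with $t>0$, and put $a=\min\{d_p(x)-t,D\}\geq0$. The open balls $B(p,a)$, $B(q,D-a)$, and $B(x,t)$ are disjoint. By the Bishop--Gromov inequality,
\[
v(t)\leq1-v(a)-v(D-a)=v(\pi-a)-v(D-a)\leq\delta\max v'.\qedhere
\]
\end{proof}

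\begin{lemma}\label{lem:low}
Let $k\geq2$ and $n\geq2k+2$. If $\delta=\delta(n)$ is small enough and $M$ is as in Theorem \ref{thm:pairs}, then $H^j(M;\mathbb F)=0$ for $2\leq j\leq k$ and every field $\mathbb F$.
\end{lemma}

\begin{proof}
Put $m=k+2-j$, so that $2\leq m\leq k$, and restrict $s\mapsto p_s$ to an equatorial $\s^{m-1}\subseteq\R^m$. We choose small numbers $r$, $\eta$, and $\delta\leq\eta$ in this order, depending only on $n$ and $k$. By Lemma \ref{lem:excess}, we may assume $d_{p_s}+d_{p_{-s}}\leq\pi+\eta$ for all $s$. Evaluating at $p_t$ and using the hypothesis gives
\begin{equation}\label{eq:isometry}
|d(p_s,p_t)-d(s,t)|\leq2\eta.
\end{equation}

First, we construct a $(k+1)$-tame function near the points $p_s$. Let $e_1,\dots,e_m$ be the standard basis of $\R^m$, and let $u_i^\pm=-\cos d(p_{\mp e_i},\cdot)$. Then $u_i^++u_i^-\leq\eta$, so at each point at most one of these two functions exceeds $\eta$. Let $\chi(t)$ be the average of $\max\{t-a,0\}^2$ with respect to a smooth probability density on $a\in[\eta,2\eta]$. This function is smooth and vanishes for $t\leq\eta$, and it satisfies
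\[
\chi'\geq0,\qquad0\leq\chi''\leq2,\qquad t\chi'(t)\geq2\chi(t).
\]
Define $h:M\to\R$ and $\Pi:M\to\R^m$ by
\[
h=\sum_{i=1}^m\big(\chi(u_i^+)+\chi(u_i^-)\big),\qquad\Pi=\sum_{i=1}^m\big(\chi(u_i^+)-\chi(u_i^-)\big)e_i.
\]
Compose the support functions of Lemma \ref{lem:distance}(2) with $\chi$ and add them. Their gradients have length at most one, and at most $m$ terms contribute at any point. We obtain support functions $\varphi$ for $h$ with Hessians bounded above and
\[
\sigma_{k+1}(\Hess\varphi)\leq2m-(k+1)\sum_{i,\pm}u_i^\pm\chi'(u_i^\pm)\leq2k-2(k+1)h.
\]
So $h$ is $(k+1)$-tame on $T=\{h>\frac k{k+1}\}$. By Lemma \ref{lem:Morse}(2), every map from a finite complex to $T$ induces zero on $H^{k+1}$. Note also that $\Pi$ does not vanish on $T$.

By \eqref{eq:isometry}, we have $|u_i^\pm\mp s_i|\leq2r+2\eta$ on $B(p_s,2r)$. On this ball, $h$ is therefore close to $\sum s_i^2=1$, and $\langle\Pi,s\rangle$ is close to $\sum|s_i|^3\geq m^{-1/2}$. Choosing $r$ and $\eta$ small enough, we arrange that
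\begin{equation}\label{eq:tube}
B(p_s,2r)\subseteq T\qquad\text{and}\qquad\langle\Pi,s\rangle>0\ \text{ on }B(p_s,2r).
\end{equation}

Second, let $K$ be the $j$-skeleton of a triangulation of $M$. We claim that the map $K\times\s^{m-1}\to M$, $(x,s)\mapsto x$, is homotopic to a map $\Theta$ with
\begin{equation}\label{eq:Theta}
\Theta(K\times\{s\})\subseteq B(p_s,2r)\qquad\text{for all }s.
\end{equation}
Set $r_{m-1}=r$, and recursively let $2r_i$ be the radius $r'$ that Corollary \ref{cor:deformation}(2) assigns to $r_{i+1}$. Take $\eta\leq r_0/4$, and take $\delta$ smaller than the numbers $\eps$ assigned to $r_0,\dots,r_{m-1}$. Triangulate $\s^{m-1}$ by simplices $\Delta$ of diameter at most $r_0/2$, and choose points $s_\Delta\in\Delta$. By \eqref{eq:isometry}, $d(p_s,p_{s_\Delta})\leq r_0$ for all $s\in\Delta$.

By induction on $i$, we deform the map so that it sends $K\times\Delta$ into $B(p_{s_\Delta},r_i)$ for every $i$-simplex $\Delta$. For $i=0$ the boundary of $\Delta$ is empty. For $i>0$, the set $K\times\partial\Delta$ is already sent into $B(p_{s_\Delta},2r_{i-1})$. In both cases
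\[
\dim(K\times\Delta)\leq j+m-1=k+1\leq n-k-1,
\]
so Corollary \ref{cor:deformation}(2), applied to the points $p_{s_\Delta}$ and $p_{-s_\Delta}$, provides the required homotopy relative to $K\times\partial\Delta$. These homotopies fit together and extend to $K\times\s^{m-1}$. The final map satisfies \eqref{eq:Theta}.

Finally, let $z\in H^j(M;\mathbb F)$, and let $\omega$ generate $H^{m-1}(\R^m\setminus\{0\};\mathbb F)$. By \eqref{eq:tube} and \eqref{eq:Theta}, the map $\Theta$ takes values in $T$, and $\Pi\circ\Theta$ is homotopic in $\R^m\setminus\{0\}$ to the projection $(x,s)\mapsto s$. The class $z|_T\cup\Pi^*\omega$ has degree $k+1$, so
\[
0=\Theta^*\big(z|_T\cup\Pi^*\omega\big)=z|_K\times\omega|_{\s^{m-1}}.
\]
By the K\"unneth formula, $z|_K=0$. Hence $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
The case $k=1$ is covered by \cite{GS77}, so let $k\geq2$. Covering projections do not increase distances. Lifting the points $p_s$ arbitrarily, we see that every cover of $M$ satisfies the same hypotheses as $M$.

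If $\pi_1(M)$ were non-trivial, some cover $M'$ would have fundamental group $\Z_\nu$ for a prime $\nu$. The map $H^2(\Z_\nu;\Z_\nu)\to H^2(M';\Z_\nu)$ is injective, since the classifying map is $2$-connected. This contradicts Lemma \ref{lem:low}. Thus $M$ is simply connected.

We may assume $\delta\leq\frac1{50(k+1)^2}$. Lemma \ref{lem:low} and Theorem \ref{thm:gap} then show that $H^j(M;\mathbb F)=0$ for $1\leq j\leq n-k-1$ and all fields $\mathbb F$. Since $n-k-1\geq\frac n2$, duality implies that $M$ is an integral homology sphere. Again $M$ is homeomorphic to $\s^n$ by \cite{Smale61}.
\end{proof}

\section{Proof of Theorem \ref{thm:RP}}\label{sec:B}

We perturb the round metric on $\s^n=\s^1*\s^{n-2}$ so that the circle becomes longer while $\Ric_2\geq2$ is preserved.

\begin{proof}[Proof of Theorem \ref{thm:RP}]
For $b>0$ and small $\delta>0$, define
\[
\mu(s)=1+\frac\delta{s+b},\qquad P(s)=1-\int_0^s\mu=1-s-\delta\ln\Big(1+\frac sb\Big),
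\]
and let $s_0$ be the positive zero of $P$. Let $\phi(r)$ solve
\[
\phi''=-\mu(\phi^2)\phi,\qquad\phi(0)=\sqrt{s_0},\qquad\phi'(0)=0.
\]
Then $\phi'^2=P(\phi^2)$, and $\phi$ decreases to a first zero $r_0$, where $\phi'(r_0)=-1$. By uniqueness of solutions, $\phi$ is even about $0$ and odd about $r_0$. Put $f=-c\phi'$ with $c=1/(\mu(s_0)\sqrt{s_0})$. Then $f$ is odd about $0$ with $f'(0)=1$, and it is even about $r_0$ with $f(r_0)=c$. Hence
\[
dr^2+f(r)^2dt^2+\phi(r)^2g_{\s^{n-2}},\qquad r\in[0,r_0],\quad t\in\R/2\pi\Z,
\]
is a smooth metric on $\s^n$. The antipodal map is an isometry, so the metric descends to $\RP^n$.

Let $H$ be the span of $\partial_r$ and $\partial_t$, let $V$ be the tangent space of $\s^{n-2}$, and write $s=\phi^2$ and $\kappa=\mu(s)-1>0$. By the curvature formulas for doubly warped products, the curvature operator is a multiple of the identity on each of the following subspaces, with the indicated eigenvalue:
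\begin{align*}
\Lambda^2H:&\qquad-\frac{f''}f=\mu+2s\mu'=1+\kappa\,\frac{b-s}{b+s}\geq1-\kappa,\\
H\wedge V:&\qquad-\frac{\phi''}\phi=-\frac{f'\phi'}{f\phi}=1+\kappa,\\
\Lambda^2V:&\qquad\frac{1-\phi'^2}{\phi^2}=\frac1s\int_0^s\mu\geq1.
\end{align*}
For orthonormal $x$ and $y$, it follows that $\sec(x,y)\geq1+\kappa Q(y)$, where
\[
Q(y)=|(x\wedge y)_{H\wedge V}|^2-|(x\wedge y)_{\Lambda^2H}|^2.
\]
Write $x=\alpha h+\beta v$ with unit vectors $h\in H$ and $v\in V$. On $x^\perp$, the quadratic form $Q$ has eigenvalue $\beta^2-\alpha^2$ on the line $H\cap h^\perp$, eigenvalue $1$ on $\beta h-\alpha v$, and eigenvalue $\alpha^2$ on $V\cap v^\perp$. Any two of these eigenvalues have non-negative sum. Thus $\Ric_2\geq2$ for $0<r<r_0$, and everywhere by continuity.

Now fix $b=\frac18$ and let $\delta\to0$. We have $s_0=1-\delta\ln9+O(\delta^2)$ and $\mu(s_0)=1+\frac89\delta+O(\delta^2)$, so
\[
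c=1+\big(\ln3-\tfrac89\big)\delta+O(\delta^2)>1
\]
for small $\delta$. The circle $r=r_0$ is the fixed-point set of a group of isometries, so it is a closed geodesic of length $2\pi c$ in $\s^n$. All sectional curvatures lie in $[1-8\delta,1+8\delta]$. By Klingenberg's estimate \cite{Klingenberg61}, the injectivity radius of $\s^n$ is at least $\pi/\sqrt{1+8\delta}$, which exceeds $\frac{c\pi}2$. Quarter arcs of the circle are therefore minimal. The point $t=\frac\pi2$ on the circle has distance $\frac{c\pi}2$ from both of the antipodal points $t=0$ and $t=\pi$. Hence the quotient $\RP^n$ has diameter at least $\frac{c\pi}2>\frac\pi2$.
\end{proof}

\begin{remark}\label{rem:negative}
The verification of $\Ric_2\geq2$ did not use the value of $b$. For $b=\delta^2$, the curvature of $H$ at $s=3b$ equals $1-\frac1{8\delta}$. So $\Ric_2\geq2$ implies no lower bound on sectional curvature. Also, the metrics with $b=\frac18$ satisfy $\Ric_k\geq k$ for all $k\geq2$. They show that $\diam M>\frac\pi2$ is not sufficient in Theorem \ref{thm:gap} for any $k$ with $2\leq k<\frac n2$.
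\end{remark}

\end{document}
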